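\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
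\newcommand{\eps}{\varepsilon}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\ddt}{\frac{\rd}{\rd t}}
\newcommand{\pscal}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\| #1\|}
\let\Re\relax
\let\Im\relax
\DeclareMathOperator{\Re}{Re}
\DeclareMathOperator{\Im}{Im}
\allowdisplaybreaks

\title[The inverse problem of TDDFT with point nuclei]{The inverse problem of time-dependent density functional theory: point nuclei and finite-time breakdown}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove short-time existence and uniqueness of the potential that reproduces a prescribed positive density on the torus, for densities that may have moving cusps. This gives the Runge--Gross theorem and the existence of the Kohn--Sham potential for Coulomb electrons in the field of point nuclei, provided the density does not vanish. For data that are smooth in time we obtain a one-to-one correspondence between explicit spaces of singular potentials and densities. We also show that the restriction to short times cannot be removed: in three dimensions, the Kohn--Sham potential of a smooth positive density can blow up.
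\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Time-dependent density functional theory (TDDFT) describes the dynamics of $N$ electrons through their one-particle density. It rests on an inverse problem: given a density $\rho(t,x)$ and an initial wavefunction $\Psi_0$, find the external potential $V(t,x)$ under which the Schr\"odinger evolution of $\Psi_0$ has density $\rho$. Runge and Gross~\cite{RG84} treated uniqueness, and van Leeuwen~\cite{Lee99} existence, by Taylor expansion in time. Such expansions fail for Coulomb systems~\cite{FLLS16}, and the nonlinear equation to which the problem reduces loses derivatives~\cite{MTWB10}.

The first rigorous solution in the continuum is due to Lauritsen, Lewin and Oldenburg~\cite{LLO26a}. They work on the torus, allow the Coulomb interaction, and obtain a unique potential for a short time when $\rho$ is positive and analytic in space. In~\cite{LLO26b} they extended this to densities in $H^4$, with potentials in $H^2$. Neither result covers point nuclei, whose potential is unbounded and whose densities have cusps~\cite{Kat57} that do not even belong to $H^{5/2}$. The extension to point nuclei is listed as an important open problem in~\cite{LLO26a}. These works also leave open whether the potential exists for as long as the density is regular and positive.

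In this paper we \textbf{solve the inverse problem for point nuclei}, which are allowed to move. Our class of densities has exactly the Besov regularity of a moving cusp $|x-R(t)|$, and the potentials we obtain have that of $|x-R(t)|^{-1}$. The class does not depend on the interaction. It contains the density of a Coulomb system that starts in an eigenstate, with the nuclei initially at rest. Hence, if such a density is positive, it is reproduced for a short time by non-interacting electrons.

The arguments of~\cite{LLO26a,LLO26b} differentiate the wavefunction several times with respect to the center of mass, which the nuclear cusps forbid. We \textbf{differentiate once in time} instead, and use the identity
\begin{equation}\label{eq:key}
\ddt\pscal{\partial_t\Psi,\cH_V\,\partial_t\Psi}=\int\partial_tV\,\big(3\rho_{\partial_t\Psi}-\partial_t^2\rho_\Psi\big),
\end{equation}
where $\cH_V$ is the Hamiltonian. The highest derivative $\partial_t^2\Psi$ enters the right side only through $\partial_t^2\rho_\Psi$, which is prescribed. No derivative is lost, and the many-body cusps never have to be described.

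One would then like the potential to exist on the whole time interval. We prove that \textbf{global existence is false}. For every $N\geq4$ we construct a smooth positive density on the three-dimensional torus, and a smooth Slater determinant, for which the non-interacting potential blows up in finite time. Singular times were known on finite lattices~\cite{LU08,CD26}. For a different model, with an imaginary potential, numerical evidence of shocks is reported in~\cite{LLO26c}. To our knowledge ours is the first example for the usual Kohn--Sham problem in the continuum with a smooth positive density.

Several questions remain. Positivity of the density is assumed, as in~\cite{LLO26a,LLO26b}, and it is not known for general Coulomb ground states. We do not treat the whole space $\R^3$. Our counterexample is $C^\infty$, and we do not know whether analytic data can blow up.

\medskip
\paragraph{\textbf{Organization of the paper.}} The results are stated in Section~\ref{sec:main} and applied to TDDFT in Section~\ref{sec:tddft}. Section~\ref{sec:force} contains the basic estimates. Sections~\ref{sec:direct}, \ref{sec:inverse} and~\ref{sec:blowup} treat the direct problem, the inverse problem and the counterexample. Appendix~\ref{app} lists the notation.

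\section{Main results}\label{sec:main}

We follow the conventions of~\cite{LLO26a}. Let $\Lambda=\R^D/\Z^D$ with $D\leq3$. We study
\begin{equation}\label{eq:SE}
i\partial_t\Psi=\cH_{V(t)}\Psi,\qquad\Psi(0)=\Psi_0,
\end{equation}
for normalized antisymmetric wavefunctions on $\Lambda^N$. Here $\cH_V=\cT+M_V+\cV_{ee}$ with
\[
\cT=-\sum_{j=1}^N\Delta_{x_j},\qquad M_V=\sum_{j=1}^NV(x_j),\qquad\cV_{ee}=\sum_{j<k}V_{ee}(x_j-x_k).
\]

\begin{assumption}
The interaction $V_{ee}\in L^2(\Lambda)$ is real and even.
\end{assumption}

With $X=(x_2,\dots,x_N)$ we write
\[
\rho_{\Psi_1,\Psi_2}(x)=N\int\overline{\Psi_1(x,X)}\,\Psi_2(x,X)\,\rd X.
\]
The density of $\Psi$ is $\rho_\Psi=\rho_{\Psi,\Psi}$ and its current is $j_\Psi=2\Im\rho_{\Psi,\nabla_{x_1}\Psi}$. Potentials and densities are always real, and a dot denotes a time derivative.

\begin{definition}[Spaces of potentials and densities]
For a distribution $f$ on $\Lambda$ and $m\geq0$, let $f_m$ be the part of its Fourier series with $2^m\leq\pscal p<2^{m+1}$. The Besov space $B^s_q=B^s_{2,q}$ is defined by the norm
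\[
\norm f_{B^s_q}=\big\|(2^{ms}\norm{f_m}_{L^2})_{m\geq0}\big\|_{\ell^q}.
\]
We denote by $\cD_T$ the space of all $\rho\in C^2([0,T];L^2)$ such that
\[
\sup_{0\leq t\leq T}\Big(\norm{\rho(t)}_{B^{5/2}_\infty}+\norm{\dot\rho(t)}_{B^{3/2}_\infty}+\norm{\ddot\rho(t)}_{B^{1/2}_\infty}\Big)<\infty.
\]
\end{definition}

For $D=3$, let $G$ be the periodic Coulomb potential of zero mean, with Fourier coefficients $4\pi/|p|^2$. Then $\norm{G_m}_{L^2}$ is of order $2^{-m/2}$. Thus $G$ belongs to $B^{1/2}_\infty$, but not to $H^{1/2}$.

\begin{definition}[Solutions and regular states]
A \emph{solution} on $[0,T]$ is a pair $(V,\Psi)$ satisfying~\eqref{eq:SE}, with $V\in L^\infty(0,T;L^2)$, $\int_\Lambda V(t)=0$ and $\Psi\in L^\infty(0,T;H^2)$. A wavefunction $\Psi_0\in H^2$ is \emph{regular} if $\cH_U\Psi_0\in H^1$ for some potential $U\in L^2(\Lambda)$.
\end{definition}

Regularity is a weak form of Kato's cusp conditions. For any $U\in L^2$, every eigenstate of $\cH_U$ is regular, and so is every finite superposition of such eigenstates.

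\subsection{Regularity of \texorpdfstring{$\Psi$ and $\rho$}{Psi and rho} in the field of point nuclei}
Let $D=3$ and consider
\begin{equation}\label{eq:coulomb}
V_{ee}=Z_0G,\qquad V_{\rm ext}(t,x)=-\sum_{m\geq1}Z_m\,G\big(x-R_m(t)\big)+U(t,x).
\end{equation}
The sum is finite and the $Z_m$ are real. The paths $R_m\in C^\infty([0,T];\Lambda)$ do not collide, and $U\in C^\infty([0,T]\times\Lambda)$ has zero mean in $x$.

\begin{theorem}[Dynamics with moving point nuclei]\label{thm:direct}
Let $\Psi$ solve~\eqref{eq:SE} with the interaction and the external potential~\eqref{eq:coulomb}.
\begin{enumerate}
\item[(i)] If $\Psi_0\in H^2$ and $\cH_{V_{\rm ext}(0)}\Psi_0\in H^1$, then $\Psi\in C^0([0,T];H^2)\cap C^1([0,T];H^1)$.
\item[(ii)] If $\Psi_0$ is an eigenstate of $\cH_{V_{\rm ext}(0)}$ and $\dot R_m(0)=0$ for all $m$, then $\rho_\Psi\in\cD_T$.
\end{enumerate}
\end{theorem}

The propagation of $H^2$ regularity in the presence of moving singularities is classical~\cite{Yaj87}. The purpose of Theorem~\ref{thm:direct} is to show that Coulomb systems have the regularity required below.

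\subsection{The inverse problem}
Our main result is the following.

\begin{theorem}[The inverse problem]\label{thm:main}
Let $\Psi_0$ be regular and let $\rho\in\cD_T$ satisfy, for $0\leq t\leq T$,
\begin{equation}\label{eq:compat}
\int_\Lambda\rho(t)=N,\qquad\rho(t)\geq c>0,\qquad\rho(0)=\rho_{\Psi_0},\qquad\dot\rho(0)=-\nabla\cdot j_{\Psi_0}.
\end{equation}
Then, for some $0<T'\leq T$, there is a solution $(V,\Psi)$ on $[0,T']$ with $\rho_\Psi=\rho$. It satisfies
\begin{gather*}
V\in C^0([0,T'];L^2)\cap L^\infty(0,T';B^{1/2}_\infty),\\
\Psi\in C^0([0,T'];H^2),\qquad\dot\Psi\in L^\infty(0,T';H^1).
\end{gather*}
For every $T''\leq T'$, it is the only solution on $[0,T'']$ with initial state $\Psi_0$ and density~$\rho$.
\end{theorem}

Uniqueness holds among all solutions. A competing potential need only be square integrable in space and bounded in time.

\begin{remark}[Comparison with the literature]\label{rmk:compare}
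In~\cite{LLO26a} the density is $C^2$ in time and analytic in space, hence in $\cD_T$. The main theorem of~\cite{LLO26b} assumes~\eqref{eq:compat}, the bound $V_{ee}^2\leq C(1-\Delta)$, and
\[
\rho\in\bigcap_{k=0}^2C^k([0,T];H^{4-2k}),\qquad\Psi_0\in H^2,\qquad\pscal\cP^2\Psi_0\in H^1,
\]
where $\cP=-i\sum_j\nabla_{x_j}$. It yields a solution with $V\in C^0([0,T'];H^2)$.

Theorem~\ref{thm:main} needs $3/2$ fewer derivatives of $\rho$, which is what point nuclei require. It does not contain the earlier theorems in every respect. We ask for half a derivative more on $\ddot\rho$ than~\cite{LLO26b}. Also, both earlier theorems allow initial states that violate the electron--electron cusp condition, such as smooth Slater determinants when $V_{ee}=G$, and these need not be regular.
\end{remark}

\begin{remark}[Positivity cannot be dropped]
Uniqueness may fail if $\rho(0)$ has zeros, even for an analytic density and an initial eigenstate. Take $N=D=1$, $0\leq t\leq\frac12$, $\alpha=t^4$ and $\beta=-\dot\alpha\tan(2\alpha)/(16\pi^2)$. Set
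\[
\rho=1-\cos2\alpha\cos4\pi x,\qquad\psi_\pm=\sqrt2\,\rho^{i\beta}\,(\cos\alpha\sin2\pi x\pm i\sin\alpha\cos2\pi x).
\]
Both functions start from $\sqrt2\sin2\pi x$ and have density $\rho$. Their currents equal $2\beta\partial_x\rho$ up to a constant, so $\dot\rho+\partial_xj_{\psi_\pm}=0$. This means that $V_\pm=(i\dot\psi_\pm+\partial_x^2\psi_\pm)/\psi_\pm$ is real. From $\alpha+|\partial_x\rho|\leq C\sqrt\rho$ we get $|\partial_x^2\psi_\pm|\leq C$ and $|V_\pm|\leq C(1+\dot\alpha\rho^{-1/2})$. The latter is bounded in $L^2$, since $\int\rho^{-1}=1/\sin2\alpha$. Removing the mean of $V_\pm$ multiplies $\psi_\pm$ by a time-dependent phase. As $\psi_+/\psi_-$ depends on $x$ for $t>0$, we obtain two different solutions.
\end{remark}

It is stressed in~\cite{LLO26b} that TDDFT calls for a bijection between two explicit spaces of potentials and densities, which the Sobolev theorem there does not provide. The next result gives such a bijection, locally in time, in spaces that allow fixed point nuclei.

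\begin{theorem}[One-to-one correspondence]\label{thm:bijection}
Let $V_0\in B^{1/2}_\infty$ have zero mean, and let $\Psi_0$ be an eigenstate of $\cH_{V_0}$ with $\rho_{\Psi_0}>0$.
\begin{enumerate}
\item[(i)] If $V\in C^\infty((-\infty,T];B^{1/2}_\infty)$ has zero mean and equals $V_0$ for $t\leq0$, then $\rho_\Psi\in C^\infty((-\infty,T];B^{5/2}_\infty)$.
\item[(ii)] Conversely, let $\rho\in C^\infty((-\infty,T];B^{5/2}_\infty)$ have integral $N$ and equal $\rho_{\Psi_0}$ for $t\leq0$. Then, up to some time $T'>0$, it is the density of exactly one potential as in~\emph{(i)}.
\end{enumerate}
\end{theorem}

\subsection{Breakdown in finite time}
One cannot take $T'=T$ in Theorem~\ref{thm:main}, nor in the main theorem of~\cite{LLO26b}.

\begin{theorem}[Finite-time breakdown]\label{thm:blowup}
Let $D=3$, $N\geq4$ and $V_{ee}=0$. There exist $0<T_*<T$, a density $\rho\in C^\infty([0,T]\times\Lambda)$ and a smooth Slater determinant $\Psi_0$ satisfying~\eqref{eq:compat}, with the following property. The inverse problem has a $C^\infty$ solution on $[0,T_*)$, for which
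\[
\liminf_{t\to T_*}\,(T_*-t)^{1/4}\norm{V(t)}_{L^2}>0,
\]
and it has no solution on $[0,T_*]$.
\end{theorem}

\subsection{Ideas of proof}
The force-balance equation expresses $V$ in terms of $\rho$ and first derivatives of $\Psi$. Its time derivative therefore bounds $\dot V$ in $B^{-1/2}_\infty$ in terms of $\norm{\dot\Psi}_{H^1}$. The density of an $H^1$ wavefunction lies in the predual space $B^{1/2}_1$, so the first term on the right of~\eqref{eq:key} is controlled. The second term is just out of reach of this duality, but its worst part is a total time derivative. To construct solutions without destroying~\eqref{eq:key}, we prescribe finitely many Fourier modes of the density, using the same modes of the potential. The wavefunction is not truncated.

From~\cite{LLO26a} we take the form of the force-balance equation and the idea of estimating densities by means of the total momentum. An energy estimate in $H^1$ is also used for uniqueness in~\cite{LLO26b}. Trading space derivatives for a time derivative is a classical device for nonlinear Schr\"odinger equations~\cite{Kat87}.

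For Theorem~\ref{thm:blowup} we build a self-similar solution on $\R^3$ with one $s$ orbital, three $p$ orbitals and constant density. It solves a four-component version of the incompressible Schr\"odinger flow of~\cite{CKPSW16}. We match a concentrated harmonic map to a solution of the linearized equation, as was done for heat flows in~\cite{BB11,CRS19}. Here the unknown is complex, and the additional matching condition is met by tuning the relative frequency of the orbitals. The transfer to the torus is a linear problem, because we are free to change the density by a smooth function.

\section{Applications to time-dependent density functional theory}\label{sec:tddft}

\subsection{The Runge--Gross theorem}
The following statement requires neither analyticity in time nor a short time interval.

\begin{corollary}[Runge--Gross theorem with point nuclei]
In the setting of Theorem~\ref{thm:direct}(i), assume that $\rho_\Psi>0$ on $[0,T]\times\Lambda$. Then $(V_{\rm ext},\Psi)$ is the only solution on $[0,T]$ with initial state $\Psi_0$ and density $\rho_\Psi$.
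\end{corollary}

\begin{proof}
Since $\nabla G\in B^{-1/2}_\infty$, the potential $V_{\rm ext}$ is Lipschitz in time with values in this space. Apply Proposition~\ref{prop:unique} below with $b=0$.
\end{proof}

\subsection{Kohn--Sham theory}
We first check that the Harriman--Lieb determinant~\cite{Har81,Lie83} is an admissible initial state.

\begin{lemma}[Initial determinant]\label{lem:slater}
Let $0<\rho_0\in H^2$ and $\rho_1\in H^1$, with $\int\rho_0=N$ and $\int\rho_1=0$. There is a Slater determinant $\Phi_0$, regular for $V_{ee}=0$, with $\rho_{\Phi_0}=\rho_0$ and $-\nabla\cdot j_{\Phi_0}=\rho_1$. It is smooth if $\rho_0$ and $\rho_1$ are.
\end{lemma}

\begin{proof}
Let $F(x^1)$ be a primitive of the marginal of $\rho_0/N$ in the first coordinate. By Lemma~\ref{lem:K} below there is $\theta\in H^3$ with
\[
-2\nabla\cdot\big(\rho_0\nabla\theta+\pi(N+1)\rho_0\nabla F\big)=\rho_1.
\]
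The functions $u_k=N^{-1/2}e^{i\theta+2\pi ikF}$, $1\leq k\leq N$, are periodic and belong to $H^3$. The orbitals $\sqrt{\rho_0}\,u_k$ are orthonormal and have the required density and current. With $U=\Delta\sqrt{\rho_0}/\sqrt{\rho_0}\in L^2$ we have
\[
(-\Delta+U)(\sqrt{\rho_0}\,u_k)=-\sqrt{\rho_0}\,\Delta u_k-2\nabla\sqrt{\rho_0}\cdot\nabla u_k\in H^1.\qedhere
\]
\end{proof}

\begin{corollary}[Kohn--Sham potential with point nuclei]
In the setting of Theorem~\ref{thm:direct}(ii), assume that $\rho_{\Psi_0}>0$. There exist Slater determinants $\Phi_0$, regular for $V_{ee}=0$, with $\rho_{\Phi_0}=\rho_{\Psi_0}$ and $\nabla\cdot j_{\Phi_0}=0$. For each of them the non-interacting equation has, on some interval $[0,T']$, a unique solution $(V_{\rm s},\Phi)$ with $\Phi(0)=\Phi_0$ and $\rho_\Phi=\rho_\Psi$. The state $\Phi(t)$ is a Slater determinant, and
\[
V_{\rm Hxc}:=V_{\rm s}-V_{\rm ext}\in L^\infty(0,T';H^{1/2}).
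\]
\end{corollary}

Since $G\notin H^{1/2}$, the Kohn--Sham electrons see the same nuclei, with the same charges, as the true ones.

\begin{proof}
The density $\rho=\rho_\Psi$ lies in $\cD_T$, satisfies $\dot\rho(0)=0$, and stays positive for a short time. We apply Lemma~\ref{lem:slater} and Theorem~\ref{thm:main}. The approximations of Section~\ref{sec:approx} are Slater determinants, and this property is preserved by limits in $L^2$. Subtracting the force-balance equations~\eqref{eq:force} of the two systems gives $2K_\rho V_{\rm Hxc}=Q_\Phi-Q_\Psi$, where $Q_\Phi$ is computed with $V_{ee}=0$. Lemmas~\ref{lem:Q} and~\ref{lem:K} then bound $V_{\rm Hxc}$ in $B^{1/2}_1\subset H^{1/2}$.
\end{proof}

\begin{corollary}[Breakdown of the Kohn--Sham description]
Let $D=3$, $N\geq4$ and $V_{ee}=G$. There is an interacting solution on a compact time interval, with potential bounded in $H^2$ and with a smooth positive density, whose Kohn--Sham potential blows up inside this interval for some smooth compatible initial determinant.
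\end{corollary}

\begin{proof}
Take $\rho$ from Theorem~\ref{thm:blowup}. Lemma~\ref{lem:slater} gives a smooth state compatible with $\rho$ at time $T_*$. Apply the theorem of~\cite{LLO26b} recalled in Remark~\ref{rmk:compare} forward in time and, by complex conjugation, backward in time. This produces an interacting solution with density $\rho$ on some interval $[T_*-\delta,T_*+\delta]$. Start the Kohn--Sham system from the determinant reached in Theorem~\ref{thm:blowup} at time $T_*-\delta$.
\end{proof}

\section{The force-balance equation}\label{sec:force}

\subsection{Properties of norms}
We have $B^s_1\subset H^s\subset B^s_\infty\subset B^{s'}_1$ for $s'<s$, and the last embedding is compact. It follows from the definition that
\begin{equation}\label{eq:besov}
|\pscal{f,g}|\leq\norm f_{B^s_1}\norm g_{B^{-s}_\infty},\qquad\norm f_{L^2}^2\leq C\norm f_{B^{1/2}_\infty}\norm f_{B^{-1/2}_\infty}.
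\end{equation}
The $B^s_q$ are real interpolation spaces between Sobolev spaces~\cite{BL76}. Since $H^2(\Lambda)$ is an algebra, duality and interpolation show that its elements are bounded multipliers on $H^s$ for $|s|\leq2$, and on $B^s_q$ for $|s|<2$.

\begin{lemma}[Products and densities]\label{lem:product}
If $s_1,s_2<3/2$ and $s_1+s_2>0$, then
\begin{equation}\label{eq:product}
\norm{fg}_{B_1^{s_1+s_2-3/2}}\leq C\norm f_{H^{s_1}}\norm g_{H^{s_2}}.
\end{equation}
If moreover $s_1,s_2\geq0$ and $0\leq s\leq2$, then, for functions on $\Lambda^N$ without any symmetry,
\begin{align}
\norm{\rho_{\Psi_1,\Psi_2}}_{B_1^{s_1+s_2-3/2}}&\leq C\norm{\pscal\cP^{s_1}\Psi_1}_{L^2}\norm{\pscal\cP^{s_2}\Psi_2}_{L^2},\label{eq:dens1}\\
\norm{\rho_{\Psi_1,\Psi_2}}_{H^s}&\leq C\norm{\Psi_1}_{H^2}\norm{\Psi_2}_{H^s}.\label{eq:dens2}
\end{align}
\end{lemma}

\begin{proof}
The first bound is standard, and we recall the argument. The block $(f_kg_l)_m$ vanishes unless the two largest of $k,l,m$ differ by at most $2$. By Bernstein's inequality, its $L^2$ norm is at most $C2^{\frac32\min(k,l,m)}\norm{f_k}_{L^2}\norm{g_l}_{L^2}$. Its contribution to the left side of~\eqref{eq:product} is thus at most $C2^{ks_1}\norm{f_k}_{L^2}2^{ls_2}\norm{g_l}_{L^2}$ times
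\[
2^{-(l-k)(3/2-s_1)},\qquad2^{-(k-l)(3/2-s_2)}\qquad\text{or}\qquad2^{-(k-m)(s_1+s_2)},
\]
according to whether $k$, $l$ or $m$ is the smallest index. We sum using the Young and Cauchy--Schwarz inequalities.

Next, define $\psi_i$ on $\Lambda$ by $\widehat\psi_i(P)=\norm{\mathbf 1(\cP=P)\Psi_i}_{L^2}$. Multiplication by $e^{-ip\cdot x_1}$ shifts the total momentum by $-p$, so
\[
|\widehat\rho_{\Psi_1,\Psi_2}(p)|\leq N\sum_P\widehat\psi_1(P)\widehat\psi_2(P+p).
\]
The sum is the Fourier coefficient of $\overline{\psi_1}\psi_2$. Our norms increase with the moduli of the Fourier coefficients, and $\norm{\psi_i}_{H^s}=\norm{\pscal\cP^s\Psi_i}_{L^2}\leq C\norm{\Psi_i}_{H^s}$ for $s\geq0$. Hence~\eqref{eq:dens1} and~\eqref{eq:dens2} follow from the scalar bounds.
\end{proof}

Taking $s_1=s_2=1$ in~\eqref{eq:dens1} and using~\eqref{eq:besov}, we obtain
\begin{equation}\label{eq:form}
\norm{M_f\Psi}_{H^{-1}}\leq C\norm f_{B^{-1/2}_\infty}\norm\Psi_{H^1}.
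\end{equation}
Sobolev's inequality in one variable gives
\begin{equation}\label{eq:mult}
\begin{aligned}
\norm{M_f\Psi}_{L^2}&\leq C\min\big(\norm f_{L^2}\norm\Psi_{H^{7/4}},\ \norm f_{H^1}\norm\Psi_{H^1}\big),\\
\norm{M_f\Psi}_{H^1}&\leq C\min\big(\norm f_{H^1}\norm\Psi_{H^2},\ \norm f_{H^2}\norm\Psi_{H^1}\big),
\end{aligned}
\end{equation}
and likewise $\norm{\cV_{ee}\Psi}_{L^2}\leq C\norm\Psi_{H^{7/4}}$. Thus, for $V\in L^2$, the operator $\cH_V$ is self-adjoint on $H^2$ with form domain $H^1$. With constants that are uniform for $V$ bounded in $L^2$,
\begin{equation}\label{eq:KR}
\norm\Psi_{H^2}\leq C\big(\norm{\cH_V\Psi}_{L^2}+\norm\Psi_{L^2}\big),\qquad\pscal{\Psi,(\cH_V+C)\Psi}\asymp\norm\Psi_{H^1}^2.
\end{equation}

\subsection{Bounding the nonlinear terms}
Let $K_rf=-\nabla\cdot(r\nabla f)$. For $r\in H^1$ and $f\in L^2$, this is defined by $\pscal{K_rf,h}=\pscal{f,K_rh}$ for smooth $h$. Let $\cW=\sum_{k\geq2}V_{ee}(x_1-x_k)$, and let $\partial^\alpha$ denote the derivative in the $\alpha$-th coordinate of $x=x_1$. Summing over repeated indices, we set
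\[
Q_{\Psi_1,\Psi_2}=\Re\Big(4\partial^\alpha\partial^\beta\rho_{\partial^\alpha\Psi_1,\partial^\beta\Psi_2}+2\Delta\rho_{\cW\Psi_1,\Psi_2}-2\partial^\alpha\big(\rho_{\partial^\alpha\Psi_1,\cW\Psi_2}+\rho_{\cW\Psi_1,\partial^\alpha\Psi_2}\big)\Big)
\]
and $Q_\Psi=Q_{\Psi,\Psi}$. This real bilinear form is symmetric.

\begin{lemma}[Bounds on $Q$ and $K$]\label{lem:Q}
We have
\begin{align*}
\norm{Q_{\Psi_1,\Psi_2}}_{B_1^{-5/2}}&\leq C\norm{\Psi_1}_{H^2}\norm{\Psi_2}_{H^1},&\norm{K_rf}_{B_1^{-5/2}}&\leq C\norm r_{H^1}\norm f_{B^{1/2}_\infty},\\
\norm{Q_{\Psi_1,\Psi_2}}_{B_1^{-3/2}}&\leq C\norm{\Psi_1}_{H^2}\norm{\Psi_2}_{H^2},&\norm{K_rf}_{B_\infty^{-3/2}}&\leq C\norm r_{H^2}\norm f_{B^{1/2}_\infty}.
\end{align*}
\end{lemma}

\begin{proof}
The first bound on $K$ follows from~\eqref{eq:product} for $r\nabla f$, with exponents $(1,-\frac34)$. The second holds because $H^2$ multiplies $B^{-1/2}_\infty$. For the first term of $Q$ we use~\eqref{eq:dens1} with exponents $(1,0)$ and $(1,1)$.

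The operators $\cW:H^{7/4}\to L^2$ and $|\cW|^{1/2}:H^{3/4}\to L^2$ are bounded, by Sobolev's inequality, and all functions of $\cW$ commute with $\cP$. We may distribute $\cW$ evenly over the two factors, or put it on the first one. Then~\eqref{eq:dens1} gives
\begin{align*}
\norm{\rho_{\cW\Phi_1,\Phi_2}}_{B_1^{2s-3}}&\leq C\norm{\Phi_1}_{H^s}\norm{\Phi_2}_{H^s},&&s\in\{1,2\},\\
\norm{\rho_{\cW\Phi_1,\Phi_2}}_{B_1^{s-5/4}}&\leq C\norm{\Phi_1}_{H^2}\norm{\Phi_2}_{H^s},&&s\in\{0,1\}.
\end{align*}
For $\Psi_2\in H^1$, the three interaction terms of $Q$ are therefore bounded in $B_1^{-9/4}$, $B_1^{-2}$ and $B_1^{-9/4}$. For $\Psi_2\in H^2$, they are bounded in $B_1^{-1}$, $B_1^{-5/4}$ and $B_1^{-5/4}$.
\end{proof}

\subsection{Derivation}
We need \cite[Prop.~5.1]{LLO26a} for singular potentials. For smooth real $h$, let
\[
J_h=i[\cT,M_h]=-i\sum_j\big(\Delta h(x_j)+2\nabla h(x_j)\cdot\nabla_{x_j}\big).
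\]

\begin{proposition}[Force-balance equation]
For $V\in L^2$ and antisymmetric $\Psi\in H^2$,
\begin{equation}\label{eq:static}
2\Re\pscal{-i\cH_V\Psi,J_h\Psi}=\pscal{-\Delta^2\rho_\Psi-2K_{\rho_\Psi}V+Q_\Psi,h}.
\end{equation}
Every solution satisfies $\dot\rho_\Psi=-\nabla\cdot j_\Psi$ and, in the sense of distributions,
\begin{equation}\label{eq:force}
\ddot\rho_\Psi=-\Delta^2\rho_\Psi-2K_{\rho_\Psi}V+Q_\Psi.
\end{equation}
\end{proposition}

\begin{proof}
The contribution of $M_V+\cV_{ee}$ to the left side of~\eqref{eq:static} is
\[
2N\int_{\Lambda^N}(M_V+\cV_{ee})\,\nabla_{x_1}\cdot\big(|\Psi|^2\nabla h(x_1)\big).
\]
Only the part $V(x_1)+\cW$ survives the integration in $x_1$. It gives $-2K_{\rho_\Psi}V$ and the interaction terms of $Q_\Psi$. For smooth $\Psi$, the contribution of $\cT$ is given by the one-particle identity
\[
i[-\Delta,i[-\Delta,h]]=-4\partial^\alpha(\partial^\alpha\partial^\beta h)\partial^\beta-\Delta^2h.
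\]
The result extends to $H^2$ by continuity, which proves~\eqref{eq:static}.

For a solution, $\Psi$ is Lipschitz in $L^2$ and continuous in $H^1$. The derivative of $\pscal{\Psi,M_h\Psi}$ is $\pscal{\Psi,J_h\Psi}=\int j_\Psi\cdot\nabla h$. Since $J_h$ is symmetric, this function is Lipschitz with derivative $2\Re\pscal{\dot\Psi,J_h\Psi}$. Now~\eqref{eq:force} follows from~\eqref{eq:static}.
\end{proof}

\section{The density of a Coulomb system (Proof of Theorem~\ref{thm:direct})}\label{sec:direct}

\subsection{Time regularity for linear equations}
Let $A(t)$, $0\leq t\leq T$, be self-adjoint with domain $H^2$, uniformly bounded from below, and smooth in $t$ as an operator from $H^2$ to $L^2$. By Kato's theorem \cite[Ch.~5, Thm.~4.8]{Paz83}, it generates a unitary propagator that is bounded and strongly continuous on $H^2$. By interpolation the same holds on $H^1$. Let $i\dot\Phi=A\Phi$ with $\Phi(0)=\Phi_0$, and define the formal initial derivatives by
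\[
i\Phi_{k+1}=\sum_{l=0}^k\binom klA^{(l)}(0)\Phi_{k-l}.
\]

\begin{lemma}[Time regularity]\label{lem:linear}
Let $k\geq1$ and $s\in\{1,2\}$. If $\Phi_0,\dots,\Phi_{k-1}\in H^2$ and $\Phi_k\in H^s$, then $\Phi\in C^{k-1}([0,T];H^2)\cap C^k([0,T];H^s)$.
\end{lemma}

\begin{proof}
We may assume $A\geq1$. By induction, $\Phi$ is $C^{k-1}$ in $H^2$. By the equation it is then $C^k$ in $L^2$ and $C^{k+1}$ in $H^{-2}$. Set
\[
y=\Phi^{(k)}+A^{-1}\sum_{l=1}^k\binom klA^{(l)}\Phi^{(k-l)}.
\]
Then $i\Phi^{(k+1)}=Ay$, and $y-\Phi^{(k)}$ is continuous in $H^2$. Differentiating gives
\[
i\dot y=Ay+ikA^{-1}\dot Ay+f
\]
with $f$ continuous in $H^2$. The operator $A^{-1}\dot A$ is bounded on $H^2$. It is bounded on $L^2$ as the adjoint of $\dot AA^{-1}$, and hence also on $H^1$. The Duhamel equation for $y$ is therefore uniquely solvable both in $L^2$ and in $H^s$. Since $y(0)\in H^s$, we conclude that $y$ is continuous in $H^s$.
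\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bijection}(i)]
For $A=\cH_{V(t)}$ all the $\Phi_k$ are multiples of $\Psi_0$. Hence $\Psi$ is smooth in time with values in $H^2$, and so is $\rho_\Psi$, by~\eqref{eq:dens2}. By~\eqref{eq:force} and Lemma~\ref{lem:Q}, $\Delta^2\rho_\Psi$ is smooth with values in $B^{-3/2}_\infty$.
\end{proof}

\subsection{Concluding the proof of Theorem~\ref{thm:direct}}
We freeze the nuclei by a change of variables, in the manner of~\cite{Hun86,KY91}. Let $\chi$ be a smooth cutoff with small support, equal to $1$ near $0$, and set
\[
\beta(t,x)=\frac12\operatorname{curl}\sum_m\chi(x-R_m(t))\,\dot R_m(t)\times(x-R_m(t)).
\]
This vector field is divergence free and equals $\dot R_m$ near $R_m$. Its flow $\phi_t$ preserves volume, and $\phi_t(R_m(0))=R_m(t)$. The function
\[
\Phi(t,y_1,\dots,y_N)=\Psi(t,\phi_t(y_1),\dots,\phi_t(y_N))
\]
solves $i\dot\Phi=A\Phi$, where $A(t)$ is the operator $\cH_{V_{\rm ext}(t)}+i\sum_j\beta(t,x_j)\cdot\nabla_{x_j}$ written in the new variables. Its differential part has smooth coefficients. We have $|\partial_t^k(\phi_t(y)-\phi_t(y'))|\leq C_k\operatorname{dist}(y,y')$, and $\phi_t$ is bi-Lipschitz. Therefore
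\[
\big|\partial_t^k\,G\big(\phi_t(y)-\phi_t(y')\big)\big|\leq C_k\operatorname{dist}(y,y')^{-1}.
\]
This covers the interaction and, with $y'=R_m(0)$, the nuclei. By Hardy's inequality, $A$ satisfies the assumptions of Lemma~\ref{lem:linear}.

In case (i) we have $A(0)\Psi_0\in H^1$. We apply the lemma with $k=s=1$ and change variables back.

In case (ii) we have $\beta(0)=0$, so that
\[
A(0)=\cH_{V_{\rm ext}(0)},\qquad\dot A(0)=M_{\dot U(0)}+i\sum_j\dot\beta(0,x_j)\cdot\nabla_{x_j}.
\]
Thus $\Phi_1\in H^2$ and $\Phi_2\in H^1$. By the lemma and~\eqref{eq:dens2}, $\rho_\Phi$ is $C^1$ in $H^2$ and $C^2$ in $H^1$. Let $\rho=\rho_\Psi=\rho_\Phi\circ\phi_t^{-1}$ and $D_t=\partial_t+\beta\cdot\nabla$. Then $\rho$ and $D_t\rho$ are continuous in $H^2$, and $D_t^2\rho$ is continuous in $H^1$. The identities
\begin{equation}\label{eq:Dt}
\dot\rho=D_t\rho-\beta\cdot\nabla\rho,\qquad\ddot\rho=D_t^2\rho-\beta\cdot\nabla(D_t\rho+\dot\rho)-\dot\beta\cdot\nabla\rho
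\end{equation}
show that $\rho\in C^2([0,T];L^2)$. Since $V_{\rm ext}$ is bounded in $B^{1/2}_\infty$, Equation~\eqref{eq:force} and Lemma~\ref{lem:Q} bound $\Delta^2\rho$ in $B^{-3/2}_\infty$. Hence $\rho$ is bounded in $B^{5/2}_\infty$. Inserting this in~\eqref{eq:Dt} gives $\rho\in\cD_T$.\qed

\section{The inverse problem (Proof of Theorems~\ref{thm:main} and~\ref{thm:bijection})}\label{sec:inverse}

\subsection{Properties of the operator \texorpdfstring{$K_r$}{Kr}}
For $2\pi\leq n\leq\infty$, let $\Pi=\Pi_n$ be the projection onto the Fourier modes with $0<|p|\leq n$. It commutes with derivatives and has norm one on all our spaces. For finite $n$, we denote by $X_n$ the space of real functions in its range.

\begin{lemma}[Uniform invertibility]\label{lem:K}
Let $r\in H^2$ with $r\geq c>0$. On the range of $\Pi$, the operator $L=\Pi K_r\Pi$ is an isomorphism from $H^{s+1}$ to $H^{s-1}$ for $|s|\leq2$, and from $B_q^{s+1}$ to $B_q^{s-1}$ for $|s|<2$. The norm of its inverse is bounded in terms of $s$, $c$ and $\norm r_{H^2}$, uniformly in $n\leq\infty$.
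\end{lemma}

\begin{proof}
The case $s=0$ follows from $\pscal{f,Lf}\geq c\norm{\nabla f}_{L^2}^2$. For finite $n$ and $f\in X_n$, we have
\[
\pscal{\Delta Lf,\Delta f}=\int r|\nabla\Delta f|^2+\int\nabla\Delta f\cdot[\Delta,r]\nabla f,
\]
where $[\Delta,r]=(\Delta r)+2\nabla r\cdot\nabla$. Sobolev's inequality gives $\norm{[\Delta,r]\nabla f}_{L^2}\leq C\norm r_{H^2}\norm f_{H^{11/4}}$. Interpolating $H^{11/4}$ between $H^1$ and $H^3$, we obtain $\norm f_{H^3}\leq C\norm{Lf}_{H^1}$. This is the case $s=2$, and it extends to $n=\infty$ by taking weak limits. The case $s=-2$ follows by duality, and the others by interpolation.
\end{proof}

\subsection{Uniqueness}

\begin{proposition}[Uniqueness]\label{prop:unique}
Let $(V,\Psi)$ be a solution on $[0,T]$ with $\rho_\Psi\geq c>0$ and $\dot\Psi\in L^\infty(0,T;H^1)$. Assume that $V=a+b$, where $a$ is Lipschitz in time with values in $B^{-1/2}_\infty$ and $b\in L^\infty(0,T;H^2)$. Then no other solution has the same initial state and the same density.
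\end{proposition}

\begin{proof}
Let $(\widetilde V,\widetilde\Psi)$ have the same initial state and the same density $\rho$. Set $u=\widetilde V-V$ and $\xi=\widetilde\Psi-\Psi$. By~\eqref{eq:force} and~\eqref{eq:SE},
\[
2K_\rho u=Q_{\widetilde\Psi+\Psi,\xi},\qquad i\dot\xi=\cH_a\xi+M_b\xi+M_u\widetilde\Psi.
\]
Lemmas~\ref{lem:Q} and~\ref{lem:K}, followed by~\eqref{eq:form}, give
\[
\norm u_{B^{-1/2}_\infty}+\norm{\dot\xi}_{H^{-1}}\leq C\norm\xi_{H^1}.
\]
By~\eqref{eq:KR}, the energy $E=\pscal{\xi,(\cH_a+C)\xi}$ is equivalent to $\norm\xi_{H^1}^2$. It is Lipschitz in time by~\eqref{eq:form}, because $\xi$ is bounded in $H^2$ and Lipschitz in $L^2$. Almost everywhere,
\[
\dot E\leq2\Re\pscal{\dot\xi,\cH_a\xi}+CE=-2\Re\pscal{\dot\xi,M_b\xi}-2\Re\pscal{\dot\xi,M_u\widetilde\Psi}+CE.
\]
The first term on the right is at most $CE$, by~\eqref{eq:mult}. Since the two densities agree,
\[
2\Re\pscal{\partial_t\widetilde\Psi,M_u\widetilde\Psi}=\int u\dot\rho=2\Re\pscal{\dot\Psi,M_u\Psi}.
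\]
The second term therefore equals $2\Re\pscal{\dot\Psi,M_u\xi}$, which is at most $CE$ by~\eqref{eq:form}. Gr\"onwall's lemma gives $\xi=0$, and then $u=0$.
\end{proof}

\subsection{Prescribing finitely many modes}\label{sec:approx}
Let $\Psi_0$ and $\rho$ be as in Theorem~\ref{thm:main}. By~\eqref{eq:force}, the initial potential has to be
\[
V_0=\tfrac12K_{\rho(0)}^{-1}\big(-\ddot\rho(0)-\Delta^2\rho(0)+Q_{\Psi_0}\big)\in B^{1/2}_\infty.
\]

\begin{lemma}[The initial potential]\label{lem:V0}
We have $\cH_{V_0}\Psi_0\in H^1$.
\end{lemma}

\begin{proof}
Let $U\in L^2$ have zero mean and satisfy $\cH_U\Psi_0\in H^1$. Writing $J_h=i(\cT M_h-M_h\cT)$ and using~\eqref{eq:mult}, we find $\norm{J_h\Psi_0}_{H^{-1}}\leq C\norm h_{H^1}$. Hence~\eqref{eq:static}, applied with the potential $U$, shows that $2K_{\rho(0)}(V_0-U)+\ddot\rho(0)\in H^{-1}$. By Lemma~\ref{lem:K} we get $V_0-U\in H^1$, and we conclude with~\eqref{eq:mult}.
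\end{proof}

Fix a finite $n$, which we omit from the notation. Choose $\sigma\in C^\infty([0,T];X_n)$ within distance $1/n$ of $\Pi\rho$ in $C^2([0,T];H^3)$, with the same derivatives of order $0$, $1$ and $2$ at $t=0$. For $\Psi\in H^2$ with $r:=\rho_\Psi>0$, let $L=\Pi K_r\Pi$. By Lemma~\ref{lem:K} there is a unique $W\in X_n$ such that $V=V_0+W$ satisfies
\begin{equation}\label{eq:galerkin}
2\Pi K_rV=-\ddot\sigma-\Delta^2\sigma+\Pi Q_\Psi.
\end{equation}
It is a smooth function of $t$ and of finitely many quadratic forms in $\Psi$, each of which is bounded on $H^2\times H^1$. It vanishes at $(0,\Psi_0)$. The semilinear equation
\begin{equation}\label{eq:approx}
i\dot\Psi=\cH_{V_0}\Psi+M_{W(t,\Psi)}\Psi,\qquad\Psi(0)=\Psi_0,
\end{equation}
thus has a unique maximal solution that is continuous in $H^2$ and $C^1$ in $L^2$. It persists as long as $\norm\Psi_{H^2}$ and $1/\min r$ stay bounded.

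\begin{lemma}[The energy identity]\label{lem:identity}
The solution of~\eqref{eq:approx} satisfies $\Pi r=\sigma$. The function $w=\dot\Psi$ is continuous in $H^1$ and $C^1$ in $H^{-1}$, the potential $W$ is $C^1$ in time, and
\begin{equation}\label{eq:identity}
\ddt\pscal{w,\cH_Vw}=3\pscal{w,M_{\dot V}w}-\pscal{\dot V,\ddot\sigma}.
\end{equation}
\end{lemma}

\begin{proof}
By~\eqref{eq:force} and~\eqref{eq:galerkin}, the function $y=\Pi r-\sigma$ solves $\ddot y=-\Delta^2y$ in $X_n$. Its initial data vanish by~\eqref{eq:compat}, so $y=0$.

We now work on a compact interval of existence, with constants that may depend on $n$. The group $e^{-it\cH_{V_0}}$ is bounded on $H^1$. Duhamel's formula and Lemma~\ref{lem:V0} show that $d(t)=\norm{\Psi(t+\delta)-\Psi(t)}_{H^1}$ satisfies
\[
d(0)\leq C\delta,\qquad d(t)\leq Cd(0)+C\int_0^t(\delta+d(s))\,\rd s.
\]
Hence $\Psi$ is Lipschitz in $H^1$, and $W$ is Lipschitz. We may then differentiate~\eqref{eq:approx} to get
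\[
i\dot w=\cH_{V_0}w+f,\qquad f=M_Ww+M_{\dot V}\Psi,
\]
with $f$ bounded in $H^1$. By Duhamel's formula $w$ is continuous in $H^1$, which implies the other regularity claims. In particular $e^{it\cH_{V_0}}w$ is $C^1$ in $H^1$, and so
\[
\ddt\pscal{w,\cH_{V_0}w}=2\Re\pscal{\cH_{V_0}w,-if}=-2\Re\pscal{\dot w,f}.
\]
Adding the derivative of $\pscal{w,M_Ww}$ gives
\[
\ddt\pscal{w,\cH_Vw}=\pscal{w,M_{\dot V}w}-2\Re\pscal{\dot w,M_{\dot V}\Psi}.
\]
For $h\in X_n$, the constraint $\Pi r=\sigma$ implies $\pscal{h,\ddot\sigma}=2\Re\pscal{\dot w,M_h\Psi}+2\pscal{w,M_hw}$. Taking $h=\dot V(t)\in X_n$ proves~\eqref{eq:identity}.
\end{proof}

\subsection{Uniform bounds}
We have no uniform bound on the third derivative of $\sigma$. We therefore split off the part of $V$ that contains $\ddot\sigma$, and set
\[
b=-\tfrac12L^{-1}\ddot\sigma,\qquad a=V-b,\qquad z=w+iM_b\Psi=-i\cH_a\Psi.
\]
Then $a-V_0\in X_n$, and~\eqref{eq:galerkin} and~\eqref{eq:approx} give
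\begin{gather}
2L(a-V_0)=-\Delta^2\sigma+\Pi(Q_\Psi-2K_rV_0),\label{eq:a}\\
2L\dot a=-\Delta^2\dot\sigma+2\Pi q,\qquad q:=Q_{\Psi,w}-K_{\dot r}a,\label{eq:adot}\\
i\dot z=\cH_aw+M_{\dot a}\Psi.\label{eq:zdot}
\end{gather}

\begin{proposition}[Energy estimate]\label{prop:energy}
There are $T'>0$ and $R>0$, independent of $n$, such that the solution of~\eqref{eq:approx} exists on $[0,T']$ and satisfies there
\begin{equation}\label{eq:boot}
\norm\Psi_{H^2}+\norm w_{H^1}\leq R,\qquad r\geq c/2.
\end{equation}
\end{proposition}

\begin{proof}
Constants $C_0$ depend only on the data of Theorem~\ref{thm:main}, while constants $C_R$ may also depend on $R$. Neither depends on $n$. Note that $w(0)=-i\cH_{V_0}\Psi_0$ does not depend on $n$ either. We take $R>\norm{\Psi_0}_{H^2}+\norm{w(0)}_{H^1}$ and work on the largest interval starting at $0$ on which~\eqref{eq:boot} holds.

\smallskip
\emph{Step 1: Bounds depending on $R$.} By~\eqref{eq:dens2}, $\norm r_{H^2}+\norm{\dot r}_{H^1}\leq C_R$. Let $g=L^{-1}\Delta\dot\sigma$. We apply Lemmas~\ref{lem:Q} and~\ref{lem:K} to the definitions of $b$ and $g$, then to~\eqref{eq:a}, and then to~\eqref{eq:adot}. This gives
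\begin{equation}\label{eq:CR1}
\norm b_{B^{5/2}_\infty}+\norm g_{B^{3/2}_\infty}+\norm a_{B^{1/2}_\infty}+\norm q_{B^{-5/2}_1}+\norm{\dot a}_{B^{-1/2}_\infty}\leq C_R.
\end{equation}
From~\eqref{eq:form}, \eqref{eq:mult} and~\eqref{eq:zdot} we deduce
\begin{equation}\label{eq:CR2}
\norm z_{H^1}+\norm{\dot z}_{H^{-1}}\leq C_R.
\end{equation}

\emph{Step 2: Lower-order bounds independent of $R$.} Interpolating these estimates, we find
\[
\norm{a(t)-a(0)}_{L^2}+\norm{z(t)-z(0)}_{L^2}\leq C_Rt^{1/2},\qquad\norm{r(t)-\rho(0)}_{H^{7/4}}\leq C_Rt^{1/4}.
\]
Since $\norm{b(0)}_{H^2}\leq C_0$, there is $T_R>0$ such that $r\geq3c/4$ and $\norm a_{L^2}+\norm z_{L^2}\leq C_0$ for $t\leq T_R$. From $\cH_a\Psi=iz$ and~\eqref{eq:KR} we get $\norm\Psi_{H^2}\leq C_0$, hence $\norm r_{H^2}\leq C_0$. Using Lemma~\ref{lem:K} again, we obtain for $t\leq T_R$
\begin{equation}\label{eq:C0}
\norm\Psi_{H^2}+\norm b_{H^2}+\norm g_{H^1}+\norm V_{L^2}+\norm z_{L^2}+\norm w_{L^2}\leq C_0.
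\end{equation}

\emph{Step 3: The modified energy.} Since $\ddot\sigma=-2Lb$, Equations~\eqref{eq:identity} and~\eqref{eq:adot} give
\begin{multline}\label{eq:five}
\ddt\pscal{w,\cH_Vw}=3\pscal{w,M_{\dot a}w}+2\pscal{q,b}\\
+3\pscal{w,M_{\dot b}w}+2\pscal{\dot b,Lb}-\pscal{\Delta^2\dot\sigma,b}.
\end{multline}
The first two terms are bounded by $C_R$, by~\eqref{eq:besov}, \eqref{eq:form} and~\eqref{eq:CR1}. We show that the other three are total derivatives, up to errors bounded by $C_R$.

For the third term, let
\[
F=\pscal{z,M_bz}+\Im\pscal{z,M_b^2\Psi}+\tfrac13\pscal{\Psi,M_b^3\Psi}.
\]
Because $w=z-iM_b\Psi$, the terms of $\dot F$ that contain $\dot b$ add up to $\pscal{w,M_{\dot b}w}$. Hence
\begin{multline*}
\dot F-\pscal{w,M_{\dot b}w}=2\Re\pscal{\dot z,M_bz}+\Im\pscal{\dot z,M_b^2\Psi}\\
+\Im\pscal{z,M_b^2w}+\tfrac23\Re\pscal{w,M_b^3\Psi}.
\end{multline*}
This is bounded by $C_R$, by~\eqref{eq:CR2} and the boundedness of $M_b$ on $H^1$.

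The fourth term is
\[
2\pscal{\dot b,Lb}=\ddt\int r|\nabla b|^2-\int\dot r|\nabla b|^2.
\]

For the fifth term, the relations $Lg=\Delta\dot\sigma$ and $Lb=-\ddot\sigma/2$ give
\begin{gather*}
\pscal{\Delta^2\dot\sigma,b}=\int r\nabla g\cdot\nabla\Delta b=-\tfrac12\pscal{g,\Delta\ddot\sigma}-\int\nabla g\cdot[\Delta,r]\nabla b,\\
\ddt\int r|\nabla g|^2=2\pscal{g,\Delta\ddot\sigma}-\int\dot r|\nabla g|^2.
\end{gather*}
Therefore
\[
-\pscal{\Delta^2\dot\sigma,b}=\frac14\ddt\int r|\nabla g|^2+\frac14\int\dot r|\nabla g|^2+\int\nabla g\cdot\big(\Delta r+2\nabla r\cdot\nabla\big)\nabla b.
\]
By Step~1, $\nabla g$ and $\nabla^2b$ are bounded in $H^{1/4}\subset L^{12/5}$, and $\nabla b$ is bounded in $H^{5/4}\subset L^{12}$. Moreover $\dot r$ and $\nabla r$ are bounded in $L^6$, and $\Delta r$ in $L^2$. H\"older's inequality thus bounds all the error terms by $C_R$.

We have shown that
\[
\left|\ddt\Big(\pscal{w,\cH_Vw}-3F-\int r|\nabla b|^2-\frac14\int r|\nabla g|^2\Big)\right|\leq C_R.
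\]
For $t\leq T_R$, the three correction terms are bounded by $C_0$, by~\eqref{eq:C0}. With~\eqref{eq:KR} we obtain $\norm w_{H^1}^2\leq C_0+C_Rt$. After decreasing $T_R$, we have $\norm\Psi_{H^2}+\norm w_{H^1}\leq C_0$ and $r\geq3c/4$. For $R>C_0$ this strictly improves~\eqref{eq:boot}. By continuity, \eqref{eq:boot} holds up to $T'=\min(T,T_R)$.
\end{proof}

\subsection{Final steps in the proof of Theorem~\ref{thm:main}}
We restore the index $n$. By~\eqref{eq:boot}--\eqref{eq:CR2} and the Arzel\`a--Ascoli theorem, a subsequence of $(\Psi_n,z_n,a_n)$ converges in $C^0([0,T'];H^{7/4}\times L^2\times L^2)$, to a limit $(\Psi,z,a)$. Since
\[
\cT\Psi_n=iz_n-(M_{a_n}+\cV_{ee})\Psi_n,
\]
the convergence of $\Psi_n$ holds in $C^0([0,T'];H^2)$, by~\eqref{eq:mult}. From $\Pi_n\rho_{\Psi_n}=\sigma_n$ and $\int\rho_{\Psi_n}=N$ we get $\rho_\Psi=\rho$.

For each $t$, the sequence $b_n(t)$ converges weakly in $H^2$ to $b(t)=-\frac12K_{\rho(t)}^{-1}\ddot\rho(t)$. This limit is continuous in time with values in $H^2$, by Lemma~\ref{lem:K}. We can now pass to the limit in~\eqref{eq:approx}, and we obtain a solution with $V=a+b$. The uniform bounds give the stated regularity. They also show that $a$ is Lipschitz in $B^{-1/2}_\infty$, so uniqueness follows from Proposition~\ref{prop:unique}.\qed

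\subsection{Higher time derivatives (Proof of Theorem~\ref{thm:bijection}(ii))}
After decreasing $T$, Theorem~\ref{thm:main} applies, and the initial potential is the given $V_0$. It remains to prove that $V$ is smooth in time. We take $\sigma=\Pi\rho$ and $T'<T$.

We extend the solution of~\eqref{eq:approx} to $t\leq0$ by $e^{-iEt}\Psi_0$, where $E$ is the eigenvalue. Then $\Psi(\cdot+\delta)$ solves a semilinear equation in $H^2$ whose nonlinearity and datum at $t=-1$ depend smoothly on $\delta$. Hence $\Psi$ is smooth in time with values in $H^2$.

Write $w_k=\partial_t^k\Psi$, $v_k=\partial_t^kV$ and $r_k=\partial_t^kr$. For $j\geq1$ we have $v_j\in X_n$ and
\begin{gather}
iw_{j+1}=\cH_Vw_j+\sum_{l=1}^j\binom jlM_{v_l}w_{j-l},\label{eq:wj}\\
2Lv_j=-\partial_t^j(\ddot\sigma+\Delta^2\sigma)+\Pi\sum_{l=0}^j\binom jlQ_{w_l,w_{j-l}}-2\Pi\sum_{l=1}^j\binom jlK_{r_l}v_{j-l}.\label{eq:vj}
\end{gather}
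We claim that for every $k\geq1$, uniformly in $n$ and in $t\leq T'$,
\begin{equation}\label{eq:induction}
\norm{w_{k-1}}_{H^2}+\norm{v_{k-1}}_{B^{1/2}_\infty}+\norm{w_k}_{H^1}+\norm{v_k}_{B^{-1/2}_\infty}\leq C_k.
\end{equation}
For $k=1$ this follows from~\eqref{eq:boot}, \eqref{eq:CR1} and~\eqref{eq:vj}. Let $k\geq2$, assume the claim for smaller indices, and set $Y=1+\norm{w_k}_{H^1}$.

We first take $j=k-1$. Lemmas~\ref{lem:Q} and~\ref{lem:K}, together with~\eqref{eq:dens2}, \eqref{eq:KR} and~\eqref{eq:besov}, give
\begin{gather*}
\norm{v_{k-1}}_{B^{1/2}_\infty}\leq C\big(1+\norm{w_{k-1}}_{H^2}\big),\\
\norm{w_{k-1}}_{H^2}\leq C\big(Y+\norm{v_{k-1}}_{L^2}\big)\leq C\Big(Y+\norm{v_{k-1}}_{B^{1/2}_\infty}^{1/2}\Big).
\end{gather*}
Both norms are thus at most $CY$. It follows that $\norm{w_l}_{H^2}\norm{w_{k-l}}_{H^1}\leq CY$ for $l<k$. Hence $\norm{r_k}_{H^1}\leq CY$, while $\norm{r_l}_{H^1}\leq C$ for $l<k$. Now~\eqref{eq:vj} with $j=k$ gives $\norm{v_k}_{B^{-1/2}_\infty}\leq CY$.

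Let $S=\sum_{l=1}^{k-1}\binom klM_{v_l}w_{k-l}$. By~\eqref{eq:form} we have $\norm S_{H^{-1}}\leq C$ and $\norm{\dot S}_{H^{-1}}+\norm{w_{k+1}}_{H^{-1}}\leq CY$. From~\eqref{eq:wj},
\begin{multline*}
\ddt\big(\pscal{w_k,\cH_Vw_k}+2\Re\pscal{w_k,S}\big)\\
=\pscal{w_k,M_{v_1}w_k}+2\Re\pscal{w_k,\dot S}-2\Re\pscal{w_{k+1},M_{v_k}\Psi}.
\end{multline*}
Differentiating the constraint $\Pi r=\sigma$ $k+1$ times gives
\[
2\Re\pscal{w_{k+1},M_{v_k}\Psi}=\pscal{v_k,\partial_t^{k+1}\sigma}-\sum_{l=1}^k\binom{k+1}l\pscal{w_l,M_{v_k}w_{k+1-l}}.
\]
Since $k\geq2$, all these terms are $O(Y^2)$. For large $C$, the quantity
\[
\pscal{w_k,(\cH_V+C)w_k}+2\Re\pscal{w_k,S}+C
\]
is therefore equivalent to $Y^2$ and has derivative $O(Y^2)$. As $w_k(0)=(-iE)^k\Psi_0$, Gr\"onwall's lemma proves~\eqref{eq:induction}. Letting $n\to\infty$, we see that all time derivatives of $V$ are bounded in $B^{1/2}_\infty$.\qed

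\section{Breakdown in finite time (Proof of Theorem~\ref{thm:blowup})}\label{sec:blowup}

It is convenient to place the singularity at $t=0$, to work with $t>0$, and to reverse time at the end. The main step is the following.

\begin{proposition}[A self-similar solution with constant density]\label{prop:selfsimilar}
There exist smooth functions $u=(u_0,\dots,u_3)$ and $V^\star$ on $([0,\infty)\times\R^3)\setminus\{(0,0)\}$, with values in $\C^4$ and $\R$, such that
\[
i\partial_tu=(-\Delta+V^\star)u,\qquad|u|=1.
\]
Under the scaling $(t,x)\mapsto(\ell^2t,\ell x)$, the potential $V^\star$ is homogeneous of degree $-2$, and each $u_j$ is homogeneous of purely imaginary degree. Moreover $V^\star(1,0)\neq0$ and $u_0$ is radial. The vector $(u_1,u_2,u_3)$ is a radial function times $x$, and it does not vanish for $t=0$, $x\neq0$.
\end{proposition}

\subsection{The profile equation}
Let $y=|x|/\sqrt t$. We look for a solution of the form
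\begin{equation}\label{eq:ansatz}
u_0=t^{i(\mu+\omega)}f(y),\qquad(u_1,u_2,u_3)=t^{i\omega}g(y)\frac x{|x|},\qquad V^\star=\frac{W(y)-\omega}t,
\end{equation}
with $\mu,\omega\in\R$. With $\cL=\partial_y^2+(\frac2y-\frac{iy}2)\partial_y$, the Schr\"odinger equation becomes
\begin{equation}\label{eq:fg}
\cL f-\mu f=Wf,\qquad\cL g-\frac2{y^2}g=Wg.
\end{equation}
We impose
\begin{equation}\label{eq:horizontal}
|f|^2+|g|^2=1,\qquad\bar ff'+\bar gg'=0.
\end{equation}
Suppose that~\eqref{eq:fg} holds with some complex function $W$. Taking the scalar product with $(f,g)$ and using~\eqref{eq:horizontal} gives
\begin{equation}\label{eq:W}
W=-|f'|^2-|g'|^2-\mu|f|^2-\frac2{y^2}|g|^2,
\end{equation}
so $W$ is automatically real. In terms of $\zeta=f/g$, the second condition in~\eqref{eq:horizontal} reads
\begin{equation}\label{eq:g}
\frac{g'}g=-\frac{\bar\zeta\zeta'}{1+|\zeta|^2}.
\end{equation}
Under this condition, \eqref{eq:fg} holds for some $W$ if and only if
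\begin{equation}\label{eq:zeta}
y^2\zeta''+2y\zeta'+2\zeta=y^2\Big(\frac i2y\zeta'+\mu\zeta\Big)+\frac{2\bar\zeta\,(y\zeta')^2}{1+|\zeta|^2}.
\end{equation}

The left side of~\eqref{eq:zeta} annihilates $y^\gamma$ and $y^{\bar\gamma}$, where
\[
\gamma=-\tfrac12+i\nu,\qquad\nu=\tfrac{\sqrt7}2.
\]
We define the \emph{amplitudes} $\alpha(y)=(\alpha_+,\alpha_-)\in\C^2$ of $\zeta$ by
\[
\zeta=\alpha_+y^\gamma+\alpha_-y^{\bar\gamma},\qquad y\zeta'=\gamma\alpha_+y^\gamma+\bar\gamma\alpha_-y^{\bar\gamma}.
\]
By variation of constants, a solution of~\eqref{eq:zeta} satisfies
\begin{equation}\label{eq:amp}
|y\alpha'|\leq C\big(y^2+y^{-1}|\alpha|^2\big)|\alpha|,
\end{equation}
uniformly for bounded $\mu$. The two terms come from the two terms on the right of~\eqref{eq:zeta}.

\subsection{The linearized equation}
If we drop the nonlinear term, the substitution $\zeta=y^\gamma h(iy^2/4)$ turns~\eqref{eq:zeta} into Kummer's equation
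\[
\xi h''+(1+i\nu-\xi)h'-ah=0,\qquad a=\frac\gamma2-i\mu.
\]
Let $\mathrm U$ be Tricomi's solution, and set
\[
Z_\mu(y)=(i/4)^a\,y^\gamma\,\mathrm U(a,1+i\nu,iy^2/4).
\]
By \cite[13.7.3]{DLMF}, $y^{-2i\mu}Z_\mu$ has an asymptotic expansion at infinity in powers of $y^{-2}$, with leading term $1$. The expansion holds in a sector, so it may be differentiated. By the connection formula \cite[13.2.42]{DLMF}, the amplitudes of $Z_\mu$ are $(c_+,c_-)+O(y^2)$ as $y\to0$, where
\[
c_+(\mu)=(i/4)^a\frac{\Gamma(-i\nu)}{\Gamma(a-i\nu)},\qquad c_-(\mu)=(i/4)^{a-i\nu}\frac{\Gamma(i\nu)}{\Gamma(a)}.
\]
These coefficients never vanish, since $\Re a=-1/4$.

\begin{lemma}[A change of sign]\label{lem:sign}
The function $\log|c_+/c_-|$ is negative at $\mu=0$ and positive at some $\mu_1>0$.
\end{lemma}

\begin{proof}
We have
\[
\Big|\frac{c_+}{c_-}\Big|=e^{-\pi\nu/2}\,\frac{|\Gamma(-\frac14+i(\mu-\frac\nu2))|}{|\Gamma(-\frac14+i(\mu+\frac\nu2))|},
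\]
which equals $e^{-\pi\nu/2}$ at $\mu=0$. Stirling's formula \cite[5.11.8]{DLMF} gives
\[
|\Gamma(-\tfrac14+is)|=\sqrt{2\pi}\,s^{-3/4}e^{-\pi s/2}\big(1+O(s^{-2})\big)\qquad\text{as }s\to+\infty,
\]
because the term of order $1/s$ in the expansion of $\log\Gamma$ is imaginary. Hence $|c_+/c_-|=1+\frac{3\nu}{4\mu}+O(\mu^{-2})$ as $\mu\to+\infty$.
\end{proof}

From now on $\mu\in[0,\mu_1]$, and all estimates are uniform in $\mu$.

\subsection{The outer and inner solutions}

\begin{lemma}[Outer solutions]\label{lem:outer}
Fix $0<\delta<1$. For small $\eps\in\C$, Equation~\eqref{eq:zeta} has a solution $\zeta^{\rm out}=\eps y^{2i\mu}q(y^{-2})$ on $[\delta,\infty)$, with $q\in C^\infty([0,\delta^{-2}])$ and $q(0)=1$. Its amplitudes at $\delta$ are continuous in $(\eps,\mu)$. With $C$ independent of $\delta$,
\[
\limsup_{\eps\to0}\,\sup_\mu\big|\eps^{-1}\alpha^{\rm out}(\delta)-(c_+,c_-)\big|\leq C\delta^2.
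\]
\end{lemma}

\begin{proof}
In the variable $\tau=y^{-2}$, the equation for $q$ is
\begin{equation}\label{eq:q}
4\tau^2q''+iq'=\cF(q,\tau q'),
\end{equation}
where
\[
\cF(q,p)=(4\mu^2-2i\mu-2)q+(8i\mu-2)p+\frac{8|\eps|^2\bar q\,(i\mu q-p)^2}{1+|\eps q|^2}.
\]
We multiply the last term by a smooth compactly supported function of $|\eps|^2(|q|^2+|p|^2)$ that equals $1$ on $[0,1]$. Then $\cF$ is globally Lipschitz, with a constant $k_0$ independent of $\eps$ and $\mu$.

Equation~\eqref{eq:q} has a unique formal power series solution with $q(0)=1$, since the terms of order $\tau^j$ determine the coefficient of $\tau^{j+1}$. Let $k\geq k_0$ be an integer, and let $P$ be the truncation of this series at degree $k+1$. It solves~\eqref{eq:q} up to $O(\tau^{k+1})$. Write $q=P+\int_0^\tau\eta$ with $\eta=O(\tau^k)$. Then~\eqref{eq:q} is equivalent to
\[
\eta(\tau)=\int_0^\tau e^{\frac i{4\tau}-\frac i{4s}}\Big(\cF(q,sq')-4s^2P''-iP'\Big)(s)\,\frac{\rd s}{4s^2}.
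\]
On continuous functions with the norm $\sup\tau^{-k}|\eta|$, the right side has Lipschitz constant at most $k_0/(2k)\leq1/2$. It thus has a unique fixed point, which depends continuously on $(\eps,\mu)$. In particular, the cutoff is inactive for small $\eps$.

By uniqueness, $q$ does not depend on $k$. Differentiating the equation for $\eta$ repeatedly gives $\eta^{(j)}=O(\tau^{k-2j})$ for $2j\leq k$. Since $k$ is arbitrary, $q$ is smooth up to $\tau=0$. For $\eps=0$, uniqueness shows that $y^{2i\mu}q(y^{-2})=Z_\mu(y)$. This proves the last claim.
\end{proof}

\begin{lemma}[Inner solutions]\label{lem:inner}
There is $\kappa\in\C\setminus\{0\}$ with the following property. Fix a small $\delta>0$. For small $\lambda>0$, Equation~\eqref{eq:zeta} has a solution $\zeta^{\rm in}$ on $(0,\delta]$ such that $1/\zeta^{\rm in}$ extends near $0$ to a smooth odd function, with derivative $1/\lambda$ at $0$. Its amplitudes at $\delta$ are continuous in $(\lambda,\mu)$. With $C$ independent of $\delta$,
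\[
\limsup_{\lambda\to0}\,\sup_\mu\big|\lambda^{-1/2}\alpha^{\rm in}(\delta)-(\kappa\lambda^{-i\nu},\bar\kappa\lambda^{i\nu})\big|\leq C\delta^2.
\]
\end{lemma}

\begin{proof}
Set $1/\zeta(\lambda s)=s\,m(s)$. Then~\eqref{eq:zeta} becomes
\[
m''+\frac4sm'=\lambda^2\Big(\frac i2(m+sm')-\mu m\Big)+\frac{2\bar m\,(m+sm')^2}{1+s^2|m|^2}.
\]
We write the left side as $s^{-4}(s^4m')'$ and integrate twice, with $m(0)=1$ and $m'(0)=0$. The contraction principle in $C^1([0,s_0])$ gives a nonvanishing solution for small $s_0$. It depends continuously on $\lambda\in[0,1]$ and $\mu$. The function $m(|x|)$ solves a semilinear Poisson equation with smooth nonlinearity near $0$ in $\R^5$. By elliptic regularity, $m$ extends to a smooth even function.

For $\lambda=0$ the function $m$ is real. Writing $s\,m(s)=\tan\vartheta(\log s)$, we find the damped pendulum equation
\[
\vartheta''+\vartheta'=\sin2\vartheta,
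\]
which describes corotational harmonic maps from $\R^3$ to $\mathbb S^3$~\cite{JK83}. The energy $\frac12\vartheta'^2+\cos^2\vartheta$ tends to $1$ at $-\infty$ and has derivative $-\vartheta'^2$. Hence $\vartheta$ stays in $(0,\pi)$ and converges at $+\infty$ to the equilibrium $\pi/2$, whose characteristic exponents are $\gamma$ and $\bar\gamma$.

The function $\zeta_0(s)=\cot\vartheta(\log s)$ therefore satisfies $|\zeta_0|+|s\zeta_0'|=O(s^{-1/3})$ at infinity. It solves~\eqref{eq:zeta} without the first term on the right. By~\eqref{eq:amp}, its amplitudes obey $|s\alpha'|\leq Cs^{-2/3}|\alpha|$ for $s\geq1$. They thus converge to a nonzero limit, which has the form $(\kappa,\bar\kappa)$ because $\zeta_0$ is real.

Fix a large $S$. By continuous dependence, $\zeta^{\rm in}(\lambda\,\cdot)\to\zeta_0$ in $C^1([s_0,S])$ as $\lambda\to0$. Set $\beta=\lambda^{-1/2}\alpha^{\rm in}$. Then $\beta(S\lambda)-(\kappa\lambda^{-i\nu},\bar\kappa\lambda^{i\nu})$ tends to $0$ when first $\lambda\to0$ and then $S\to\infty$. As long as $|\beta|\leq2|\kappa|$, the bound~\eqref{eq:amp} gives $|y\beta'|\leq C(y^2+\lambda/y)$. For small $\delta$ and large $S$, the solution hence exists up to $y=\delta$, and
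\[
|\beta(\delta)-\beta(S\lambda)|\leq C(\delta^2+S^{-1}).\qedhere
\]
\end{proof}

\subsection{Matching (Proof of Proposition~\ref{prop:selfsimilar})}
Choose $\lambda_j\to0$ such that $\kappa\lambda_j^{-i\nu}=|\kappa|$, and fix continuous logarithms of $c_\pm$ on $[0,\mu_1]$. For $p\in\C$ and $\theta\in\R$, set
\[
\lambda=\lambda_je^{-\theta/\nu},\qquad\eps=|\kappa|\lambda^{1/2}e^p.
\]
We let $(\Re p,\Im p,\theta,\mu)$ vary in the box $[-K,K]^3\times[0,\mu_1]$, with $K=1+\max|\log c_\pm|$. By Lemmas~\ref{lem:outer} and~\ref{lem:inner},
\[
\frac{\alpha_\pm^{\rm out}(\delta)}{\alpha_\pm^{\rm in}(\delta)}=e^{E_\pm},\qquad E_\pm=p+\log c_\pm(\mu)\mp i\theta+e_\pm.
\]
The errors $e_\pm$ are continuous on the box. They are as small as we like if we first take $\delta$ small and then $j$ large. Consider the four real functions
\[
\Re(E_++E_-),\qquad\Im(E_++E_-),\qquad\Im(E_--E_+),\qquad\Re(E_+-E_-).
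\]
Each is negative on the lower face and positive on the upper face of the corresponding coordinate of the box. For the first three this follows from the choice of $K$, and for the last one from Lemma~\ref{lem:sign}. By the Poincar\'e--Miranda theorem, they have a common zero. At this zero, $\zeta^{\rm in}$ and $\zeta^{\rm out}$ have the same Cauchy data at $\delta$. They define a solution $\zeta$ of~\eqref{eq:zeta} on $(0,\infty)$.

We now recover $f$ and $g$. Near $y=0$, let $\eta=1/\zeta$. We solve $f'/f=-\bar\eta\eta'/(1+|\eta|^2)$ with $f(0)=1$, and set $g=\eta f$. Then $f$ is smooth and even, $g$ is smooth and odd, and~\eqref{eq:horizontal} holds. We continue $g$ to all $y>0$ by~\eqref{eq:g} and set $f=\zeta g$. This solves~\eqref{eq:fg} and~\eqref{eq:horizontal}. By~\eqref{eq:W}, $W$ is smooth and even, with $W(0)=-3\lambda^{-2}-\mu$. The functions in~\eqref{eq:ansatz} are therefore smooth for $t>0$.

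Choose $\omega=-\mu|\eps|^2/(1+|\eps|^2)$. Then $V^\star(1,0)=W(0)-\omega<0$. For $y\geq\delta$, Equation~\eqref{eq:g} shows that $yg'/g$ is a smooth function of $\tau=y^{-2}$, with value $2i\omega$ at $\tau=0$. Together with~\eqref{eq:W}, this gives
\[
g=y^{2i\omega}\tilde g(\tau),\qquad f=y^{2i(\mu+\omega)}\tilde f(\tau),\qquad W=\omega+\tau\widetilde W(\tau),
\]
where $\tilde f$, $\tilde g$ and $\widetilde W$ are smooth up to $\tau=0$, and $\tilde g(0)\neq0$. In this region, with $\tau=t/|x|^2$,
\[
u_0=|x|^{2i(\mu+\omega)}\tilde f(\tau),\qquad(u_1,u_2,u_3)=|x|^{2i\omega}\tilde g(\tau)\frac x{|x|},\qquad V^\star=\frac{\widetilde W(\tau)}{|x|^2}.
\]
These functions are smooth up to $t=0$ for $x\neq0$. The homogeneity is clear from~\eqref{eq:ansatz}.\qed

\subsection{Final steps in the proof of Theorem~\ref{thm:blowup}}
Identify $\Lambda$ with $[-\frac12,\frac12)^3$. Let $0\leq\chi\leq1$ be smooth and radial, equal to $1$ on $\Omega=\{|x|<\frac18\}$ and supported in $\{|x|\leq\frac14\}$. Set $V=\chi V^\star$ for $0\leq t\leq1$. By homogeneity, every derivative of $V$ and of $\chi u$ is bounded by a power of $1/t$. Moreover $|V|\leq C|x|^{-2}$, so the mean of $V$ is bounded. Since $V^\star(1,0)\neq0$, we have $\norm{V(t)}_{L^2}\geq c\,t^{-1/4}$.

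\smallskip
\emph{Step 1: Orbitals at the singular time.} Let
\[
\psi_0=\chi u_0(0)+1-\chi,\qquad\psi_j=\chi u_j(0)\quad(1\leq j\leq3),\qquad\psi_j=0\quad(4\leq j<N).
\]
These functions are orthogonal by parity, and $|\psi_j|\leq1$. Let $e_0,\dots,e_{N-1}$ be real, smooth and orthonormal, with zero mean and with support in $\{|x|>\frac14\}$. Then the functions
\[
\varphi_j^0=\psi_j+i\big(1-\norm{\psi_j}_{L^2}^2\big)^{1/2}e_j
\]
are orthonormal. Their density is smooth and equals $1$ on $\Omega$. It is positive everywhere, because $(\psi_1,\psi_2,\psi_3)\neq0$ where $\chi>0$, while $\Re\varphi^0_0=1$ where $\chi=0$.

\smallskip
\emph{Step 2: An approximate solution.} Extend $u$ by zeros to a $\C^N$-valued function. Away from $x=0$, the equation $i\dot\varphi=(-\Delta+V)\varphi$ with $\varphi(0)=\varphi^0$ determines a formal Taylor series in $t$. On $\Omega\setminus\{0\}$ it is the Taylor series of $u$. By Borel's lemma there is $\Theta\in C^\infty([0,1]\times\Lambda;\C^N)$, vanishing for $x\in\Omega$, such that $\varphi^{\rm app}=\chi u+\Theta$ has this Taylor series. The error
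\[
\mathcal R=(i\partial_t+\Delta-V)\varphi^{\rm app}
\]
vanishes for $x\in\Omega$. It is smooth on $[0,1]\times\Lambda$ and vanishes to infinite order at $t=0$. The density $|\varphi^{\rm app}|^2$ is also smooth on $[0,1]\times\Lambda$, since it equals $1$ for $x\in\Omega$.

\smallskip
\emph{Step 3: The correction.} For $0<s\leq t\leq1$, let $\cU(t,s)$ be the unitary propagator of $-\Delta+V$. Since $V$ is real, a smooth solution $\psi$ of the linear equation satisfies, for $m\geq1$,
\[
\ddt\norm{\nabla^m\psi}_{L^2}\leq C_m\,t^{-1-m/2}\norm\psi_{H^{m-1}}.
\]
By induction on $m$, the norm of $\cU(t,s)$ on $H^m$ is bounded by a power of $1/s$. Therefore
\[
\xi(t)=i\int_0^t\cU(t,s)\mathcal R(s)\,\rd s
\]
is $O(t^k)$ in $H^m$ for all $k$ and $m$. By the equation $i\dot\xi=(-\Delta+V)\xi-\mathcal R$, the same holds for all its time derivatives.

The function $\varphi=\varphi^{\rm app}+\xi$ is a smooth solution of the Schr\"odinger equation for $t>0$. It tends to $\varphi^0$ in $L^2$ as $t\to0$, so its components are orthonormal. The difference $|\varphi|^2-|\varphi^{\rm app}|^2$ vanishes to infinite order at $t=0$, together with all its derivatives. Hence $|\varphi|^2$ is smooth up to $t=0$. It is positive on $[0,T_*]\times\Lambda$ for small $T_*>0$.

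\smallskip
\emph{Step 4: Conclusion.} Let $\Psi(t)$ be the Slater determinant of the orbitals $\overline{\varphi_j(T_*-t)}$. It solves~\eqref{eq:SE} on $[0,T_*)$ with the potential $V(T_*-t)$. We remove the mean of this potential by changing the phase of $\Psi$. The density is smooth and positive on $[0,T_*]\times\Lambda$. It extends to a slightly longer interval $[0,T]$ as a smooth positive function of integral $N$.

By Proposition~\ref{prop:unique}, any solution on $[0,T_*]$ with this density and initial state $\Psi(0)$ agrees with ours on $[0,T_*)$. Its potential would then be unbounded in $L^2$, which is a contradiction.\qed

\appendix
\section{Notation}\label{app}
\begin{itemize}
\item $\widehat f(p)=\int_\Lambda f(x)e^{-ip\cdot x}\,\rd x$ for $p\in2\pi\Z^D$, and $\pscal p=\sqrt{1+|p|^2}$.
\item $H^s$ is the Sobolev space on $\Lambda$ or $\Lambda^N$, with Fourier weight $\pscal p^s$.
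\item $\pscal{\cdot,\cdot}$ is the $L^2$ scalar product, antilinear on the left, or the duality pairing that extends it.
\item $M_f=\sum_jf(x_j)$, $\cP=-i\sum_j\nabla_{x_j}$ and $K_rf=-\nabla\cdot(r\nabla f)$.
\item $A\asymp B$ means that $C^{-1}B\leq A\leq CB$.
\end{itemize}

\end{document}
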